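\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\guts}{\mathrm{guts}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\topic}[1]{\vspace{8pt}\noindent\textbf{#1}\par\nopagebreak\vspace{8pt}}

\begin{document}

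\title{Volumes of 3-manifolds with essential laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, orientable, hyperbolic 3-manifold containing an essential lamination. We prove that the volume of $M$ is at least the volume of the guts of the lamination. For incompressible surfaces, this is a theorem of Agol, Storm, and Thurston.
\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

Essential laminations are a common generalization of incompressible surfaces and taut foliations \cite{GO}. If one cuts a closed hyperbolic 3-manifold along an essential lamination $\lambda$ and discards the $I$-bundles and solid tori of the characteristic submanifold, one is left with a compact manifold $\guts(\lambda)$, see \cite{A, GK}. By Thurston's hyperbolization theorem, it has a finite-volume hyperbolic metric with totally geodesic boundary, in which the frontier annuli are cusps. We denote the volume of this metric by $\vol(\guts(\lambda))$. Our starting point is the following estimate, where $v_8=3.66\dots$ is the volume of the regular ideal octahedron.

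\begin{theorem}[\cite{AST}]\label{TAST}
If $S$ is a closed incompressible surface in a closed, orientable, hyperbolic 3-manifold $M$, then
$$\vol(M)\ge\vol(\guts(S))\ge -v_8\,\chi(\guts(S)).$$
\end{theorem}

Agol \cite{A} had earlier proved $\vol(M)\ge-2v_3\,\chi(\guts(S))$, where $v_3=1.01\dots$ is the volume of the regular ideal tetrahedron. That weaker inequality also holds for laminations that are tight, i.e.~whose lift to the universal cover has Hausdorff leaf space, see Agol \cite{A} and Kuessner \cite{K}. As far as we know, it has remained open whether Theorem~\ref{TAST} holds for laminations, even for tight ones.

The proof in \cite{AST} begins by isotoping $S$ to a minimal surface. A lamination usually has no transverse measure, so it has no total area to minimize, and there is no known general way to make its leaves minimal in a given metric, see \cite[Questions 4.1 and 4.2]{C}. In this paper we settle the problem for all essential laminations.

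\begin{theorem}\label{Tmain}
Let $\lambda$ be an essential lamination in a closed, orientable, hyperbolic 3-manifold $M$. Then $\vol(M)\ge\vol(\guts(\lambda))$.
\end{theorem}

Equality holds if $\lambda$ is a totally geodesic surface. Miyamoto \cite{My} showed that a hyperbolic 3-manifold with geodesic boundary has volume at least $-v_8\chi$, so we obtain:

\begin{corollary}
Under the same hypotheses, $\vol(M)\ge-v_8\,\chi(\guts(\lambda))$. In particular, if $\vol(M)<v_8$, then every complementary region of every essential lamination in $M$ is a union of $I$-bundles and solid tori.
\end{corollary}

Our method has features in common with Li's construction of laminations from left orders \cite{Li}. Li labels the sectors of a branched surface by elements of an ordered group instead of by weights. Comparing labels tells the sheets how to pass one another, the sectors with trivial label are deleted, and a lamination appears in the limit without any measure. We also use an order, here to produce minimal surfaces. The proof goes as follows.

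The sides of the leaves in the universal cover are partially ordered by inclusion, and this order takes the place of the left order. We cut $M$ into small cells and equivariantly give each lifted cell a position in the order. A face between two cells is then a sector labeled by the interval between their positions, and we discard it if the interval is trivial. A fixed point theorem lets us choose the positions so that the areas of the faces are balanced around every cell. The order then gives an instruction for removing the cells of any competing surface, one at a time, without increasing area. In the limit we get nested area-minimizing surfaces (Theorem~\ref{Tminimal}). They bound a region $W$ in $M$. We collapse the thin part of $W$ and apply Perelman's theorem to its double, as in \cite{AST}.

We do not show that these minimal surfaces are isotopic to the leaves, and they may well be compressible. What we show instead, using a volume cocycle, is that the double of $W$ has at least the simplicial volume of the double of the guts.

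Nested families of minimizers for $\mathbb{Z}^n$-periodic problems were constructed by Moser \cite{Mo}, Bangert \cite{Ba}, and Caffarelli--de la Llave \cite{CL}. Our cocycle is related to the truncation of simplices in \cite{A,K} and to the additivity of simplicial volume \cite{Gr}.

\section{Guts, tree sets, and scalar curvature}\label{Ssetup}

This section collects the definitions and the known results that we use.

\begin{notation}
We write $\tM$ for the universal cover of $M$ and $G=\pi_1(M)$. Scalar curvature is denoted by $R$, and $R^-=\max\{-R,0\}$. Simplicial volume is denoted by $\|\cdot\|$.
\end{notation}

\topic{Essential laminations and guts}

A \emph{complementary region} of $\lambda$ is the completion of a component of $M\setminus\lambda$ in the path metric. Splitting along leaves and thickening isolated leaves do not change the existing complementary regions. After these operations, $\lambda$ is fully carried by an essential branched surface, and by \cite{GO} its lift $\widetilde\lambda$ has the following properties.
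\begin{enumerate}
\item[(L1)] Every leaf of $\widetilde\lambda$ is a properly embedded plane, and so separates $\tM$. No leaf is adjacent to complementary regions on both sides.
\item[(L2)] $M$ is covered by arbitrarily small lamination charts whose lifts meet each leaf of $\widetilde\lambda$ in at most one plaque.
\end{enumerate}
Property (L2) is the statement that a subarc of an $I$-fiber of the branched surface neighborhood cannot be homotoped into a leaf.

\begin{definition}
A \emph{hyperbolic gut} is a compact connected submanifold $\Gamma$ of a complementary region $V$ such that
\begin{enumerate}
\item the frontier $A$ of $\Gamma$ in $V$ is a union of $\pi_1$-injective annuli whose spanning arcs are not homotopic into $\partial V$ fixing endpoints;
\item $\Gamma\setminus A$ has a complete finite-volume hyperbolic metric with non-empty totally geodesic boundary.
\end{enumerate}
We denote the volume of this metric by $\vol(\Gamma)$.
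\end{definition}

The components of $\guts(\lambda)$ are disjoint hyperbolic guts, and this is all that we need to know about them.

\begin{assumption}
In sections \ref{Sthin} and \ref{Scocycle}, $M$ is closed, oriented, and hyperbolic, $\lambda$ satisfies (L1) and (L2), and $\Gamma_1,\dots,\Gamma_k$ are disjoint hyperbolic guts. We set $\mathcal{V}=\sum_j\vol(\Gamma_j)$. Our goal is to prove $\vol(M)\ge\mathcal{V}$.
\end{assumption}

Let $\cU$ be the set of complementary regions of $\widetilde\lambda$ that contain a lift of some $\Gamma_j$. Each $U\in\cU$ is a closed, simply connected subset of $\tM$. Let $\cL(U)$ be its set of boundary leaves. For $U'\ne U$ in $\cU$, let $\ell(U,U')\in\cL(U)$ be the leaf that separates $\mathrm{int}(U)$ from $U'$.

Let $Q\subset U$ be a lift of $\Gamma_j$. It is simply connected, and its frontier in $U$ consists of \emph{strips}. Each strip separates $U$, and its two boundary lines lie in different leaves. Hence a path in a leaf that exits $Q$ can only return through the same line, so every leaf meets $Q$ in a connected set or not at all. The hyperbolic metric identifies $Q$ minus its strips with a convex set $C_Q\subset\mathbb{H}^3$ bounded by disjoint geodesic planes, one for each leaf that meets $Q$. Each strip $S$ corresponds to a cusp point $p_S\in\partial\mathbb{H}^3$ at which its two adjacent planes are tangent. These are the only tangencies between the planes.

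\topic{Tree sets}

A \emph{tree set} is a countable partially ordered set $\cH$ with an order-reversing involution $\fh\mapsto\fh^*$, such that $\fh$ is never comparable to $\fh^*$, and any $\fh$ is comparable to $\fk$ or to $\fk^*$ for every $\fk$. The sides of countably many leaves of $\widetilde\lambda$, ordered by inclusion, form a tree set. A group acts \emph{without inversions} if it preserves this structure and no element sends any $\fh$ to $\fh^*$.

Let $T$ be the compact space of functions $x\colon\cH\to[0,1]$ such that $x(\fh^*)=1-x(\fh)$ and
\begin{equation}\label{Etree}
\fh<\fk\quad\Longrightarrow\quad x(\fh)=0\ \text{ or }\ x(\fk)=1 .
\end{equation}
If $\cH$ is finite, $T$ is the usual dual tree \cite{D}. It has one edge for each pair $\{\fh,\fh^*\}$, and $x(\fh)$ runs from $0$ to $1$ along this edge and is locally constant elsewhere. In general, exhaust $\cH$ by finite tree sets $\cH_i$ with dual trees $T_i$. Then $T$ is the inverse limit of the $T_i$ under maps that collapse edges. Hence $T$ is a dendrite \cite[Chapter X]{N}, and preimages in $T$ of subtrees of $T_i$ are connected.

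Dendrites are absolute retracts \cite{Bo}. A subcontinuum of a dendrite is a dendrite or a point, and pairwise intersecting subcontinua have a non-empty connected intersection. We will use the theorem of Eilenberg and Montgomery \cite{EM}: a multivalued self-map of a compact metric absolute retract has a fixed point if its graph is closed and its values are non-empty and acyclic.

\topic{Area-minimizing sets}

See \cite{AFP,Si} for sets of finite perimeter. A set $E\subset\tM$ of locally finite perimeter is a \emph{minimizer} if $\Per(E;O)\le\Per(F;O)$ whenever $O$ is bounded and open and $E\triangle F$ is compactly contained in $O$. The empty set and $\tM$ are allowed.

\begin{lemma}\label{Lcriterion}
If $\Per(Z\cap E)\le\Per(Z)$ and $\Per(Z\setminus E)\le\Per(Z)$ for every bounded set $Z$ of finite perimeter, then $E$ is a minimizer.
\end{lemma}
\begin{proof}
Let $F$ and $O$ be as above. We may enlarge $O$ so that its boundary is smooth. If $F\supset E$, apply the first inequality to $Z=F\cap O$. The sets $Z$ and $Z\cap E$ agree near $\partial O$, so $\Per(E;O)\le\Per(F;O)$. The case $F\subset E$ follows by taking complements. The general case follows from
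$$\Per(E\cup F;O)+\Per(E\cap F;O)\le\Per(E;O)+\Per(F;O).\qedhere$$
\end{proof}

In dimension three, a minimizer agrees almost everywhere with an open set bounded by a smooth properly embedded minimal surface, and we always use this representative. Since $M$ is compact, the regularity is uniform. That is, in a ball of a fixed radius about any of its points, the boundary is a single graph over its tangent plane, with uniform bounds on the derivatives of each order.

In particular, if a minimizer meets a very small ball, then it fills more than $2/5$ of a suitable larger concentric ball. So there is an $r_0>0$ such that
\begin{equation}\label{Etwo}
\text{no ball of radius $r_0$ meets three pairwise disjoint minimizers.}
\end{equation}

\topic{Scalar curvature and simplicial volume}

Perelman's work implies that a closed oriented Riemannian 3-manifold $M'$ with $R\ge-6$ satisfies $\vol(M')\ge v_3\|M'\|$, see \cite{P}, \cite[section 93]{KL} and \cite{AST}. We need an integral version.

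\begin{lemma}\label{LPerelman}
Let $X'$ be a compact oriented Riemannian 3-manifold with minimal boundary, and let $DX'$ be its double. Then
$$2\int_{X'}(R^-/6)^{3/2}\ \ge\ v_3\|DX'\|.$$
\end{lemma}
\begin{proof}
First let $M'$ be closed, connected, and Riemannian with $\|M'\|>0$. By Perelman's inequality and scaling, $M'$ has no metric with $R\ge0$. So the Yamabe constant $y$ of the given metric is negative, and it is realized by a conformal metric $g'$ with $R=-6$, see \cite{LP}. Thus $-y=6\,\vol(M',g')^{2/3}\ge6(v_3\|M'\|)^{2/3}$. H\"older's inequality gives $-y\le\|R^-\|_{L^{3/2}}$ for the given metric. Hence $\int_{M'}(R^-/6)^{3/2}\ge v_3\|M'\|$, and this is trivial if $\|M'\|=0$.

Since $\partial X'$ is minimal, the doubled metric on $DX'$ is a uniform limit of smooth metrics that have uniformly bounded scalar curvature and agree with it outside shrinking neighborhoods of $\partial X'$, see \cite[section 3]{Mi}. Apply the closed case to these metrics.
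\end{proof}

For oriented 3-manifolds with empty or toral boundary, simplicial volume is additive under connected sum and under gluing along incompressible tori \cite{Gr,So}. A compressible boundary torus splits off a solid torus summand. Hence every such manifold $Y$ satisfies
\begin{equation}\label{Edouble}
\|DY\|=2\|Y,\partial Y\|.
\end{equation}

\section{Construct minimal surfaces from a tree set}\label{Sminimal}

In this section, we realize the order relations of a tree set by minimizers.

\begin{theorem}\label{Tminimal}
Let $M$ be a closed Riemannian manifold, and suppose $G=\pi_1(M)$ acts without inversions on a tree set $\cH$. Then there are minimizers $E(\fh)\subset\tM$, $\fh\in\cH$, such that, up to sets of measure zero,
\begin{equation}\label{Efamily}
E(g\fh)=gE(\fh),\qquad E(\fh^*)=\tM\setminus E(\fh),\qquad E(\fh)\subset E(\fk)\ \text{ if }\fh<\fk.
\end{equation}
\end{theorem}

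The theorem allows $E(\fh)$ to be empty or all of $\tM$. In our application, Proposition~\ref{Pdegree} supplies the non-triviality that we need.

Given points $y_1,\dots,y_n\in T$ with weights $m_i\ge0$, we call $x\in T$ a \emph{median} if, for every $\fh$, the number $x(\fh)$ minimizes the function $t\mapsto\sum_i m_i|t-y_i(\fh)|$ on $[0,1]$. This is a closed condition on $(x,y_i,m_i)$. If $x$ is a median, then for every $\fh$ the points with $y_i(\fh)>x(\fh)$ carry at most half of the total weight.

\begin{lemma}\label{Lmedian}
The medians form a non-empty subcontinuum of $T$.
\end{lemma}
\begin{proof}
For each $\fh$, the minimizing values of $t$ form a closed interval $J_\fh$, and $\{x : x(\fh)\in J_\fh\}$ is a subcontinuum that does not change if we replace $\fh$ with $\fh^*$. It suffices to show that any two of these subcontinua meet, and we may assume they come from $\fh<\fk$. By \eqref{Etree}, either the points with $y_i(\fh)=0$ or the points with $y_i(\fk)=1$ carry at least half of the weight. So $0\in J_\fh$ or $1\in J_\fk$. Every pair of values allowed by \eqref{Etree} is attained at some point of $T$, hence the two subcontinua meet.
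\end{proof}

We first prove a discrete version of Theorem~\ref{Tminimal}. Let $\mathcal{X}$ be a locally finite graph on which $G$ acts, freely and with finitely many orbits on the vertices. Let $w\ge0$ be a $G$-invariant weight on the edges. For a finite set $Z$ of vertices, let $w(\partial Z)$ be the total weight of the edges with exactly one endpoint in $Z$.

\begin{lemma}\label{Lgraph}
There are sets of vertices $S(\fh)$ that satisfy the analogue of \eqref{Efamily}, and such that $w(\partial(Z\cap S(\fh)))\le w(\partial Z)$ for every finite set $Z$ and every $\fh$.
\end{lemma}
\begin{proof}
A \emph{labeling} is an equivariant map $f$ from the vertices to $T$. It is determined by its values at orbit representatives $a_1,\dots,a_r$, so the space of labelings is the compact absolute retract $T^r$.

\vspace{6pt}
\noindent
Step 1. Find balanced labelings.
\vspace{6pt}

Fix a metric $d$ on $T$. For a vertex $a=ga_i$, let $d_a(x,y)=d(g^{-1}x,g^{-1}y)$. Given an integer $n\ge 1$ and a labeling $f$, give the edge $ab$ the reduced weight
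$$m(ab)=w(ab)\cdot\min\bigl\{1,\ n\,(d_a+d_b)(f(a),f(b))\bigr\}.$$
This weight is $G$-invariant, is at most $w$, and depends continuously on $f$. It vanishes on every edge whose endpoints have the same label.

Assign to $f$ the set of labelings $f'$ such that each $f'(a_i)$ is a median of the $f$-labels of the neighbors of $a_i$, with weights $m$. This multivalued map has closed graph. By Lemma~\ref{Lmedian}, its values are products of dendrites or points, so they are contractible. By the Eilenberg--Montgomery theorem, it has a fixed point $f_n$. Let $m_n$ be the reduced weight of $f_n$. By equivariance, at every vertex $a$ the label $f_n(a)$ is a median of the neighboring labels for the weights $m_n$.

After passing to a subsequence, $f_n$ converges to a labeling $f$. Choose $\theta\in(0,1)$ different from the countably many numbers $f_n(a)(\fh)$ and $f(a)(\fh)$. Since there are no inversions, there is an invariant function $\fh\mapsto\theta_\fh\in\{\theta,1-\theta\}$ with $\theta_{\fh^*}=1-\theta_\fh$. Define
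$$S(\fh)=\{a: f(a)(\fh)>\theta_\fh\},\qquad S_n(\fh)=\{a: f_n(a)(\fh)>\theta_\fh\}.$$
By \eqref{Etree} and the choice of $\theta$, the sets $S(\fh)$ satisfy \eqref{Efamily}, and $S_n(\fh)\to S(\fh)$ pointwise.

\vspace{6pt}
\noindent
Step 2. Remove vertices in the order of their labels.
\vspace{6pt}

We claim that, for every finite set $Z$,
\begin{equation}\label{Epeel}
m_n(\partial(Z\cap S_n(\fh)))\le m_n(\partial Z).
\end{equation}
By induction, it suffices to show that if $Z\not\subset S_n(\fh)$, then some vertex $a\in Z\setminus S_n(\fh)$ can be removed from $Z$ without increasing $m_n(\partial Z)$.

Choose $i$ so large that $\fh\in\cH_i$ and distinct labels of vertices of $Z$ remain distinct in the finite tree $T_i$. We view all labels in $T_i$, with edges of length one. The set $K=\{x: x(\fh)>\theta_\fh\}$ is connected. Fix $o\in K$, and let $a\in Z\setminus S_n(\fh)$ be a vertex whose label is farthest from $o$. Let $K'$ be the component of $T_i\setminus\{f_n(a)\}$ that contains $o$. Then $K\subset K'$, and by the choice of $a$, every label of a vertex of $Z$ other than $f_n(a)$ itself lies in $K'$.

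The component $K'$ has the form $\{x: x(\fk)>f_n(a)(\fk)\}$ for some $\fk\in\cH_i$. Since $f_n(a)$ is a median, the neighbors of $a$ with labels in $K'$ carry at most half of the weight at $a$. The neighbors with label $f_n(a)$ carry no weight. So the edges from $a$ to $Z$ weigh no more than the edges from $a$ to the complement of $Z$. Removing $a$ therefore does not increase $m_n(\partial Z)$, and \eqref{Epeel} follows.

\vspace{6pt}
\noindent
Step 3. Restore the weights.
\vspace{6pt}

Fix $Z$. For large $n$ we have $Z\cap S_n(\fh)=Z\cap S(\fh)$. An edge that lies in $\partial(Z\cap S(\fh))$ but not in $\partial Z$ has exactly one endpoint in $S(\fh)$. Its endpoints have different $f$-labels, so $m_n=w$ on this edge for large $n$. On all other edges, $m_n\le w$. Hence, for large $n$,
$$w(\partial(Z\cap S(\fh)))-w(\partial Z)\ \le\ m_n(\partial(Z\cap S_n(\fh)))-m_n(\partial Z)\ \le\ 0.\qedhere$$
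\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tminimal}]
The bounded sets of finite perimeter in $\tM$ form a separable space for the distance $\vol(Z\triangle Z')+|\Per(Z)-\Per(Z')|$. Let $Z_1,Z_2,\dots$ be a dense sequence.

Choose a finite partition $\mathcal{P}_0$ of $M$ into sets of finite perimeter, called cells, each lying in a small evenly covered ball. The set $Z_j$ meets finitely many lifted cells of $\mathcal{P}_0$. Project these intersections to $M$ and use them to refine $\mathcal{P}_{j-1}$ to a finite partition $\mathcal{P}_j$, ignoring null sets. Then $Z_1,\dots,Z_j$ are unions of lifted cells of $\mathcal{P}_j$.

Let $\mathcal{X}_j$ be the graph whose vertices are the lifted cells of $\mathcal{P}_j$, where two cells are joined by an edge weighted by the area of the common part of their reduced boundaries. For a finite union $Z$ of lifted cells, we have $w(\partial Z)=\Per(Z)$, see \cite[section 4.4]{AFP}. So Lemma~\ref{Lgraph} gives sets $E_j(\fh)\subset\tM$ that satisfy \eqref{Efamily}, with
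$$\Per(Z\cap E_j(\fh))\le\Per(Z)$$
for all such $Z$. Taking $Z$ to be a large union of lifted cells of $\mathcal{P}_0$, we see that the $E_j(\fh)$ have locally bounded perimeter, uniformly in $j$. Along a diagonal subsequence, $E_j(\fh)\to E(\fh)$ in $L^1_{\mathrm{loc}}$ for every $\fh$, and the limits satisfy \eqref{Efamily}.

By lower semicontinuity of perimeter, $\Per(Z\cap E(\fh))\le\Per(Z)$ for each $Z=Z_i$. By density and lower semicontinuity again, this holds for every bounded $Z$ of finite perimeter. It also holds for $\fh^*$, so $E(\fh)$ is a minimizer by Lemma~\ref{Lcriterion}.
\end{proof}

\section{Collapse the thin part}\label{Sthin}

We now prove Theorem~\ref{Tmain}, assuming one proposition whose proof occupies section~\ref{Scocycle}.

Let $\cH$ be the set of sides of the leaves in $\cL(U)$, $U\in\cU$. By (L1), $G$ acts on $\cH$ without inversions, so Theorem~\ref{Tminimal} applies. For $\ell\in\cL(U)$, let $E_\ell$ be the minimizer that corresponds to the side of $\ell$ not containing $\mathrm{int}(U)$. By \eqref{Efamily}, the sets $E_\ell$, $\ell\in\cL(U)$, are pairwise disjoint, and
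\begin{equation}\label{Ecover}
\overline{E}_{\ell(U,U')}\cup\overline{E}_{\ell(U',U)}=\tM\qquad\text{for }U\ne U'.
\end{equation}
Define
$$W_U=\tM\setminus\bigcup_{\ell\in\cL(U)}\overline{E}_\ell .$$
By \eqref{Etwo}, the union is locally finite. If two of the surfaces $\partial E_\ell$ touch at a point, they coincide near that point by the maximum principle, and then a neighborhood of the point misses $W_U$. Thus $\overline{W}_U$ is a smooth manifold with minimal boundary, and each of its boundary components lies in exactly one $\partial E_\ell$.

Let $W$ be the quotient by $G$ of the disjoint union of the $\overline{W}_U$. It is complete as a metric space. By \eqref{Ecover}, the open sets $W_U$ are disjoint, so the interior of $W$ embeds in $M$ and
$$\vol(W)\le\vol(M).$$

The manifold $W$ need not be compact. To describe its ends, let $d_\ell$ be the distance to $E_\ell$. Fix a small $\varepsilon_0>0$. Let $F\subset W$ be the image of the set of points of the $\overline{W}_U$ at which $d_\ell=d_{\ell'}<\varepsilon_0$ for two distinct leaves $\ell,\ell'\in\cL(U)$. Let $h\colon F\to(0,\varepsilon_0)$ be this common distance. Below, $C$ denotes constants that depend only on $M$.

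\begin{lemma}\label{Lthin}
If $\varepsilon_0$ is small, then $F$ is a smooth surface and is the zero section of an $I$-bundle $\mathcal{T}\subset W$ whose horizontal boundary lies in $\partial W$. There is a fiber coordinate $s\in[-1,1]$, defined up to sign, in which the metric is $N^2ds^2+g_s$. Moreover:
\begin{enumerate}
\item In suitable local coordinates on $F$, the metrics $g_s$ are uniformly equivalent to the Euclidean metric, and the first and second derivatives along $F$ of $g_s$, $\log N$, and $\log h$ are bounded by $C$.
\item $C^{-1}h\le N\le Ch$ and $|\partial_sg_s|\le Ch$.
\item For $\varepsilon\le\varepsilon_0$, a point of $W$ lies over $\{h<\varepsilon\}$ if it is within $\varepsilon/C$ of two of the sets $E_\ell$, and only if it is within $C\varepsilon$ of two of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a point of $\overline{W}_U$ that is close to both $E_\ell$ and $E_{\ell'}$. By \eqref{Etwo}, no third set is nearby. Use Fermi coordinates $(x,t)$ over a disk of uniform size in $\partial E_\ell$, so that the metric is $dt^2+\gamma(x,t)$ and $E_\ell=\{t<0\}$.

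By uniform regularity and disjointness, $\partial E_{\ell'}$ is the graph of a positive function over this disk. Both this function and $0$ solve the minimal surface equation, so it solves a homogeneous linear elliptic equation with uniformly controlled coefficients. By the Harnack and Schauder estimates, on a smaller disk it equals $\tau k(x)$, where $\tau$ is a small constant, $C^{-1}\le k\le C$, and $k$ is \emph{uniformly smooth}, i.e.~its derivatives of each order have uniform bounds.

Put $z=t/\tau$, so that $\overline{W}_U$ is locally $\{0\le z\le k(x)\}$. There
$$d_\ell=\tau z,\qquad d_{\ell'}=\tau(k-z)\,q(x,\tau z),$$
where $q$ is uniformly smooth and $q=1+O(\tau)$. Define
$$s=\frac{d_\ell-d_{\ell'}}{d_\ell+d_{\ell'}} .$$
This function is independent of the coordinates, up to sign. It is uniformly smooth in $(x,z)$, and $s_z=2/k+O(\tau)$. Writing $\nabla_x$ for the gradient with respect to $\gamma$, we have
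$$\frac{\nabla s}{|\nabla s|^2}=\frac{s_z\,\partial_z+\tau^2\nabla_xs}{s_z^2+\tau^2|\nabla_xs|^2},\qquad \frac{1}{|\nabla s|}=\frac{\tau}{(s_z^2+\tau^2|\nabla_xs|^2)^{1/2}} .$$

The flow lines of this vector field through $F=\{s=0\}$ are the fibers of $\mathcal{T}$. They are orthogonal to the level sets of $s$, so the metric has the stated form with $N=1/|\nabla s|$. Let $y$ be the $x$-coordinate of the point where a fiber meets $F$. Then $(x,z)$ is a uniformly smooth function of $(y,s)$, and $x=y+O(\tau^2)$ together with all derivatives. It follows that $N/\tau$ and $h/\tau$ are uniformly smooth in $(y,s)$ and bounded away from $0$, and that $g_s=\gamma(y,0)+O(\tau)$ together with all derivatives. This gives (1)--(3).
\end{proof}

By (2), $\int_Fh\le C\,\vol(W)<\infty$. Hence
\begin{equation}\label{Esmall}
\int_{\{h\le\varepsilon\}}h\ \longrightarrow\ 0\qquad\text{as }\varepsilon\to0.
\end{equation}

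For a small regular value $\mu$ of $h$, let $X_\mu$ be the complement in $W$ of the part of $\mathcal{T}$ over $\{h<\mu\}$. It is closed in $W$. By (3), the unit ball in $W$ about any point of $X_\mu$ has volume bounded below in terms of $\mu$. Since $W$ is complete and has finite volume, $X_\mu$ is compact.

The boundary of $X_\mu$ consists of the horizontal part $\partial_hX_\mu\subset\partial W$ and the vertical part $\partial_vX_\mu$, which is a union of annuli over $\{h=\mu\}$. Let $Y_\mu$ be the double of $X_\mu$ along $\partial_hX_\mu$. Its boundary is a union of tori.

\begin{proposition}\label{Pdegree}
If $\mu$ is sufficiently small, then $v_3\|Y_\mu,\partial Y_\mu\|\ge2\mathcal{V}$.
\end{proposition}

The next lemma closes up the ends of $W$ at a small cost.

\begin{lemma}\label{Lcollapse}
Let $\varepsilon$ be small and let $\mu<\varepsilon/4$ be a regular value of $h$. Then $X_\mu$ has a metric whose double along $\partial_vX_\mu$ is smooth and has minimal boundary, and for which
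$$\int_{X_\mu}(R^-/6)^{3/2}\ \le\ \vol(M)+C\int_{\{h\le\varepsilon\}}h\ +\ \varepsilon .$$
\end{lemma}
\begin{proof}
A metric $N^2ds^2+g_s$ has scalar curvature
\begin{equation}\label{Escalar}
R=R(g_s)-\frac{2\Delta_{g_s}N}{N}-\frac{2\,\partial_sH}{N}-H^2-|A|^2,
\end{equation}
where $A=\partial_sg_s/2N$ and $H=\mathrm{tr}A$ are the second fundamental form and mean curvature of the level sets. For the original metric, $R=-6$, and Lemma~\ref{Lthin} bounds every term on the right except $\partial_sH/N$. So $\partial_sH/N$ is bounded as well.

Choose smooth functions $\phi,\zeta\colon F\to[0,1]$ that are fixed functions of $h/\varepsilon$, with
$$\phi=\begin{cases}1& h\ge\varepsilon\\ 0& h\le\varepsilon/2\end{cases}\qquad\text{and}\qquad \zeta=\begin{cases}1& h\ge\varepsilon/2\\ 0& h\le\varepsilon/4.\end{cases}$$
By Lemma~\ref{Lthin}(1), their first and second derivatives are bounded independently of $\varepsilon$. For $0<\delta<1/2$, let $\eta=\delta+(1-\delta)\zeta^3$. Write $g_s=g_0(e^{B_s}\cdot,\cdot)$ with $B_s$ self-adjoint, and replace the metric on $\mathcal{T}$ by
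$$\eta^2N^2ds^2+g_0(e^{\phi B_s}\cdot,\cdot).$$
Nothing changes outside the part of $\mathcal{T}$ over $\{h\le\varepsilon\}$, so the rest of $X_\mu$ contributes at most $\vol(M)$ to the integral.

Over $\{\varepsilon/2\le h\le\varepsilon\}$, we have $\eta=1$. The area element of a level set is $e^{\phi\,\mathrm{tr}B_s/2}$ times that of $g_0$, so its new mean curvature is $\phi H$. Thus the horizontal boundary is still minimal, and the term $\partial_s(\phi H)/N=\phi\,\partial_sH/N$ is bounded. The other terms of \eqref{Escalar} are bounded by Lemma~\ref{Lthin}. So $|R|\le C$ on this part, and it contributes at most $C\int_{\{h\le\varepsilon\}}h$.

Over $\{h\le\varepsilon/2\}$, the metric is $\eta^2N^2ds^2+g_0$, and the level sets are totally geodesic. The first and second derivatives of $\eta$ are at most $C\zeta$, so $|R|\le C(1+\zeta/\eta)$. The volume element is at most $C\eta h$ times that of $ds^2+g_0$. Since $\zeta^3\le2\eta$, the quantity $(1+\zeta/\eta)^{3/2}\eta$ is bounded independently of $\delta$. So this part also contributes at most $C\int_{\{h\le\varepsilon\}}h$.

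Finally, over the compact set $\{\mu\le h\le\varepsilon/4\}$, the metric is $\delta^2N^2ds^2+g_0$. Modify $g_0$ and $N$ near the curves $\{h=\mu\}$, independently of $\delta$, so that $g_0$ is a product and $N$ is constant near these curves. The horizontal boundary remains totally geodesic, and the double along $\partial_vX_\mu$ is now smooth. By \eqref{Escalar}, the scalar curvature over this set does not depend on $\delta$, while the volume is $O(\delta)$. So its contribution is less than $\varepsilon$ if $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Fix a small $\varepsilon$, and choose a regular value $\mu<\varepsilon/4$ for which Proposition~\ref{Pdegree} holds. Give $X_\mu$ the metric of Lemma~\ref{Lcollapse}, and let $X'$ be its double along $\partial_vX_\mu$. The closed manifolds $DX'$ and $DY_\mu$ are the same. By Lemma~\ref{LPerelman}, \eqref{Edouble}, and Proposition~\ref{Pdegree},
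$$4\int_{X_\mu}(R^-/6)^{3/2}\ \ge\ v_3\|DY_\mu\|\ =\ 2v_3\|Y_\mu,\partial Y_\mu\|\ \ge\ 4\mathcal{V}.$$
Hence $\vol(M)+C\int_{\{h\le\varepsilon\}}h+\varepsilon\ge\mathcal{V}$. By \eqref{Esmall}, letting $\varepsilon\to0$ gives $\vol(M)\ge\mathcal{V}$.
\end{proof}

\section{The volume cocycle}\label{Scocycle}

It remains to prove Proposition~\ref{Pdegree}. We define a class in $H^3(M;\mathbb{R})$ and evaluate it in two ways, first using $\lambda$ and then using the minimal surfaces.

Let $Q\subset U$ be a lift of a gut. We use the projective model of $\mathbb{H}^3$, with the form $\langle\cdot,\cdot\rangle$ of signature $(3,1)$. Each boundary plane $P$ of $C_Q$ has a \emph{pole}, the unit spacelike vector $n_P$ such that $P\subset n_P^\perp$ and $\langle\cdot,n_P\rangle\le0$ on $C_Q$.

The poles, the cusp points, and the points of $C_Q$ all pair negatively with any interior point of $C_Q$. So they lie in a common affine chart, and they span well-defined straight segments and simplices. The cusp point $p_S$ lies on the segment joining the poles of the two planes adjacent to $S$. Call this segment $L_S$.

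Let $\Omega_U$ be the disjoint union of $U$ and $\cL(U)$. We think of an element $\ell\in\cL(U)$ as standing for everything on the far side of $\ell$. Define a projection $\pi_Q$ on $\Omega_U$ as follows.
\begin{itemize}
\item A point of $Q$ that is not in a strip goes to the corresponding point of $C_Q$.
\item A point of $U$ in or beyond the strip $S$ goes to $p_S$.
\item An element $\ell\in\cL(U)$ goes to the pole of its plane if $\ell$ meets $Q$. It goes to $p_S$ if $\ell$ lies beyond the strip $S$.
\end{itemize}
We choose the identifications with $C_Q$ equivariantly and so that they preserve orientation.

For $y_0,\dots,y_3\in\Omega_U$, let $\Delta$ be the straight simplex spanned by the $\pi_Q(y_i)$, and let $\omega_Q(y_0,\dots,y_3)$ be the signed hyperbolic volume of $\Delta\cap C_Q$. This volume is finite. Indeed, truncate $\Delta$ by the planes whose poles are among its vertices. A point $z$ of the resulting polytope pairs non-positively with every vertex of $\Delta$, so $\langle z,z\rangle\le0$. Thus $\Delta\cap C_Q$ lies in a polytope with finitely many vertices, all in $\mathbb{H}^3\cup\partial\mathbb{H}^3$.

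The function $\omega_Q$ is an alternating cocycle, since it integrates a fixed density over affine simplices. It vanishes if two of the projections coincide or three are collinear. It also vanishes if all four projections lie in one half-space $\{\langle\cdot,n_P\rangle\ge0\}$.

Let $\Omega$ be the set of families $y=(y_U)_{U\in\cU}$, with $y_U\in\Omega_U$, such that
\begin{equation}\label{Econsistent}
y_U=\ell(U,U')\quad\text{or}\quad y_{U'}=\ell(U',U)\qquad\text{whenever }U\ne U'.
\end{equation}
For $Q\subset U$, we apply $\pi_Q$ and $\omega_Q$ to elements of $\Omega$ through their $U$-coordinates.

\begin{lemma}\label{Lone}
For any four elements of $\Omega$, there is at most one $Q$ for which $\omega_Q$ is non-zero.
\end{lemma}
\begin{proof}
Suppose $\omega_Q$ and $\omega_{Q'}$ are both non-zero, where $Q\subset U$, $Q'\subset U'$, and $Q\ne Q'$. If $U\ne U'$, then at most one of the four elements has $y_U=\ell(U,U')$, and at most one has $y_{U'}=\ell(U',U)$. This contradicts \eqref{Econsistent}.

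If $U=U'$, let $S$ and $S'$ be the strips of $Q$ and $Q'$ that face each other. Each $y\in\Omega_U$ is of one of three types: (i) $\pi_Q(y)=p_S$; (ii) $\pi_{Q'}(y)=p_{S'}$; (iii) $y$ is a leaf that crosses both strips, so that $\pi_Q(y)\in L_S$ and $\pi_{Q'}(y)\in L_{S'}$. Among our four elements, at most one has type (i) and at most one has type (ii). By collinearity, at most two have type (i) or (iii), and at most two have type (ii) or (iii). This allows at most three elements, a contradiction.
\end{proof}

Thus $\omega=\sum_Q\omega_Q$ is a $G$-invariant cocycle on $\Omega$. Any equivariant map of sets $\tM\to\Omega$ pulls $\omega$ back to a singular cocycle on $M$, by evaluating on the vertices of a lifted simplex. The prism operator shows that its cohomology class does not depend on the map. Denote its value on $[M]$ by $\omega[M]$. We may compute $\omega[M]$ from any triangulation of $M$ and any equivariant map from the lifted vertices to $\Omega$.

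\begin{lemma}\label{Lfirst}
$\omega[M]=\mathcal{V}$.
\end{lemma}
\begin{proof}
For $x\in\tM$, let $y_U(x)=x$ if $x\in U$, and otherwise let $y_U(x)$ be the leaf of $\cL(U)$ that separates $x$ from $\mathrm{int}(U)$. These families satisfy \eqref{Econsistent}. Take a triangulation in which each $\Gamma_j$ is a subcomplex and each simplex lies in a small chart as in (L2).

Fix a lift $Q\subset U$ of $\Gamma_j$. The sum of $\omega_Q$ over the simplices in $Q$, modulo the stabilizer of $Q$, is the signed volume of a straightened triangulation of $\Gamma_j$, with the vertices in the annuli sent to the cusps. This is $\vol(\Gamma_j)$, as one sees by doubling, see \cite[Chapter 6]{T}.

It remains to show that $\omega_Q$ vanishes on a simplex $\sigma\not\subset Q$. Let $O$ be a lifted chart containing $\sigma$. A transversal that exits $U$ can only return through the same leaf. So by (L2), $O\cap U$ is either empty or a single slab bounded by at most two plaques. There are three cases.

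If $O\cap U$ is empty, then $y_U$ is constant on $O$.

If the slab is non-empty and misses $Q$, then it lies beyond some strip $S$. Its boundary leaves either lie beyond $S$ or are adjacent to $S$. So all the vertices of $\sigma$ project into $L_S$.

Suppose the slab meets $Q$. Since $\Gamma_j$ is compact and the charts are small, the slab meets at most one leaf of $\cL(U)$ and at most one strip of $Q$. Moreover, such a leaf meets $Q$ and is adjacent to such a strip. No vertex of $\sigma$ is in the interior of $Q$. So the vertices all project to one cusp point or into one half-space $\{\langle\cdot,n_P\rangle\ge0\}$.

In each case, $\omega_Q(\sigma)=0$.
\end{proof}

The thin part of $W$ must be mapped so that it contributes no volume. For distinct $\ell,\ell'\in\cL(U)$, let $J(\ell,\ell')$ be the set of points $y\in U$ such that, for every $Q\subset U$, the point $\pi_Q(y)$ lies on the segment from $\pi_Q(\ell)$ to $\pi_Q(\ell')$.

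\begin{lemma}\label{Lbridge}
$J(\ell,\ell')$ meets both $\ell$ and $\ell'$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to find a point in $\ell$. The strips cut $U$ into pieces, which are the vertices of a tree, and the pieces that a given leaf meets form a subtree. Let $K$ be a piece that meets $\ell$ and is as close as possible to the subtree of $\ell'$.

If $K$ is not a lift of a gut, choose any $y\in\ell\cap K$. If it is, then $\pi_K(\ell)$ is the pole of a plane $P$. The segment from this pole to $\pi_K(\ell')$ meets $n_P^\perp$ either in a point of $P$ or in the cusp point of a strip adjacent to $P$. Choose $y\in\ell\cap K$ that projects to this point.

Let $Q\ne K$ be a lift of a gut in $U$, and let $S$ be the strip of $Q$ that faces $K$. Then $\pi_Q(y)=p_S$. If $\ell$ misses $Q$, then $\pi_Q(\ell)=p_S$. If $\ell$ meets $Q$ and $\ell'$ does not, then $\ell'$ lies beyond $S$ by the choice of $K$, so $\pi_Q(\ell')=p_S$. If both leaves meet $Q$, then both meet $K$, so both are adjacent to $S$ and the segment is $L_S$. In each case, $p_S$ lies on the segment.
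\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pdegree}]
Let $\rho=r_0/20$, with $r_0$ as in \eqref{Etwo}. Choose $\mu$ so small that every point over $\{h\le\mu\}$ is within $\rho$ of two of the sets $E_\ell$.

Remove from $X_\mu$ a collar of $\partial_hX_\mu$ of width less than $\rho$. The result $X$ is homeomorphic to $X_\mu$ and is embedded in $M$. Let $X_U$ be its preimage in $W_U$. Each component of $\partial_hX_U$ is parallel to part of some $\partial E_\ell$, and we say that it has \emph{type} $\ell$.

Choose maps of sets $\psi\colon X_U\to U$, equivariantly, so that
\begin{enumerate}
\item[(a)] if $x\in\partial_hX_U$ has type $\ell$, then $\psi(x)\in\ell$;
\item[(b)] if $x$ is within $5\rho$ of $E_\ell$ and $E_{\ell'}$, for distinct $\ell,\ell'\in\cL(U)$, then $\psi(x)\in J(\ell,\ell')$.
\end{enumerate}
This is possible by \eqref{Etwo} and Lemma~\ref{Lbridge}, because $G$ acts freely on $\tM$.

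\vspace{6pt}
\noindent
Step 1. Localize $\omega[M]$ to $X$.
\vspace{6pt}

Take a triangulation of $M$ with simplices of diameter less than $\rho$ and with $X$ as a subcomplex. We may assume that no lifted vertex lies in any of the countably many surfaces $\partial E_\ell$. For a lifted vertex $x$, define $y_U(x)\in\Omega_U$ as follows.
\begin{itemize}
\item If $x\in X_U$, let $y_U(x)=\psi(x)$.
\item If $x\in E_\ell$ with $\ell\in\cL(U)$, let $y_U(x)=\ell$.
\item If $x\in W_U\setminus X_U$, let $y_U(x)$ be a leaf $\ell\in\cL(U)$, chosen equivariantly, such that $x$ is within $\rho$ of $E_\ell$.
\end{itemize}
By \eqref{Ecover}, these families satisfy \eqref{Econsistent}.

We claim that $\omega_Q(\sigma)=0$ if $Q\subset U$ and $\sigma\not\subset X_U$. No vertex of $\sigma$ is in the interior of $X_U$, so each vertex is within $\rho$ of some $E_\ell$ with $\ell\in\cL(U)$. By \eqref{Etwo}, either one or two of these sets come within $\rho$ of $\sigma$.

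If two sets $E_\ell$ and $E_{\ell'}$ do, then by (b) every $y_U(x)$ is $\ell$, $\ell'$, or a point of $J(\ell,\ell')$. So the projections are collinear.

If only one set $E_\ell$ does, then no vertex lies in $\partial_vX_U$, and by (a) every $y_U(x)$ is either the element $\ell$ or a point of the leaf $\ell$. So the projections all equal one cusp point or all lie in one half-space $\{\langle\cdot,n_P\rangle\ge0\}$. This proves the claim.

For $\sigma\subset X_U$, the projections lie in $C_Q$ or are cusp points, so $\omega_Q(\sigma)$ is the full signed volume $\mathrm{Vol}$ of the straight simplex. By Lemma~\ref{Lfirst},
\begin{equation}\label{Elocal}
\mathcal{V}=\sum_{\sigma}\ \sum_{Q\subset U}\mathrm{Vol}\bigl(\pi_Q\psi(\sigma)\bigr),
\end{equation}
where $\sigma$ runs over one lift of each oriented 3-simplex of $X$, and $U$ is the region with $\sigma\subset X_U$.

\vspace{6pt}
\noindent
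Step 2. Construct a bounded cocycle on $Y_\mu$.
\vspace{6pt}

We treat each $G$-orbit in $\cU$ separately. Fix $U$, and let $G_U$ be its stabilizer. Let $\mathcal{R}$ be the free product of groups of order two with generators $r_\ell$, $\ell\in\cL(U)$. Form $\widehat{U}$ from $\mathcal{R}\times U$ by gluing $(w,y)$ to $(wr_\ell,y)$ for $y\in\ell$. Form $\widehat{X}$ from $\mathcal{R}\times X_U$ in the same way, gluing along the horizontal boundary of type $\ell$.

The group $\mathcal{R}\rtimes G_U$ acts on both spaces, and by (a), $\psi$ extends to an equivariant map $\widehat\psi\colon\widehat{X}\to\widehat{U}$. The orientation-preserving subgroup acts freely on $\widehat{X}$, and the quotient is the corresponding union of components of $Y_\mu$.

Let $\widehat{Q}$ be a component of the union of all copies of guts in $\widehat{U}$. It meets each copy of $U$ in at most one lift of a gut. After removing its frontier, it is a copy of $\mathbb{H}^3$, tiled by reflected copies of some $C_Q$. Each frontier component is a plane made of strips. It separates $\widehat{U}$ and corresponds to a cusp point.

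Define $\pi_{\widehat{Q}}\colon\widehat{U}\to\mathbb{H}^3\cup\partial\mathbb{H}^3$ by this identification, sending everything in or beyond a frontier plane to its cusp point. If $Q=\widehat{Q}\cap U$ is non-empty, then $\pi_{\widehat{Q}}=\pi_Q$ on $U$. Otherwise $\pi_{\widehat{Q}}$ is constant on $U$. Let
$$\beta(y_0,\dots,y_3)=\sum_{\widehat{Q}}\mathrm{Vol}\bigl(\pi_{\widehat{Q}}(y_0),\dots,\pi_{\widehat{Q}}(y_3)\bigr).$$
For two distinct components, every point of $\widehat U$ projects, in at least one of them, to the cusp point facing the other. So, as in Lemma~\ref{Lone}, at most one term is non-zero. Thus $\beta$ is a cocycle with $|\beta|\le v_3$. It is invariant under the orientation-preserving subgroup and changes sign under the reflections. Therefore $\widehat\psi^*\beta$ defines a singular cocycle on $Y_\mu$ of norm at most $v_3$.

\vspace{6pt}
\noindent
Step 3. Show that the cocycle vanishes on $\partial Y_\mu$.
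\vspace{6pt}

Up to the group action, a component of $\partial\widehat{X}$ is the orbit, under the dihedral group $D=\langle r_\ell,r_{\ell'}\rangle$, of a component of $\partial_vX_U$ lying between $E_\ell$ and $E_{\ell'}$. By (b), its image lies in $D\cdot J(\ell,\ell')$. It suffices to show that every $\pi_{\widehat{Q}}$ maps this set into a line.

The copies of $U$ in $D\cdot U$ form a connected chain. If $\widehat{Q}$ misses the chain, then $\pi_{\widehat{Q}}$ is constant on it. Otherwise, after applying an element of $D$, we may assume that $\widehat{Q}$ meets $U$ in some $Q$. Let $L$ be a projective line through $\pi_Q(\ell)$ and $\pi_Q(\ell')$. Then $J(\ell,\ell')$ projects into $L$.

Now move along the chain across $\ell$. If $\ell$ misses $Q$, then all the copies on this side project to the cusp point $\pi_Q(\ell)\in L$. If $\ell$ meets $Q$, then $r_\ell$ preserves $\widehat{Q}$ and acts on $\mathbb{H}^3$ as the reflection in a plane whose pole lies on $L$. This reflection preserves $L$. So $r_\ell J(\ell,\ell')$ projects into $L$, the poles or cusp points of the two leaves bounding the next copy also lie on $L$, and we can repeat the argument there. The same applies in the other direction, across $\ell'$. Hence all of $D\cdot J(\ell,\ell')$ projects into $L$.

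\vspace{6pt}

So $\widehat\psi^*\beta$ is a cocycle on the pair $(Y_\mu,\partial Y_\mu)$. Evaluate it on the doubled triangulation of $X$. The reflection reverses both the orientation and the sign of $\beta$, so the two halves contribute equally, and by \eqref{Elocal} each contributes $\mathcal{V}$. Since the cocycle has norm at most $v_3$, we conclude that $2\mathcal{V}\le v_3\|Y_\mu,\partial Y_\mu\|$.
\end{proof}

\end{document}
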